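# Sharp a priori curvature estimates for area-minimizing currents in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheeger and Naber proved a priori curvature estimates for area-minimizing hypersurfaces. We remove the restriction on the codimension. For an area-minimizing integral current of any dimension, codimension and multiplicity, the second fundamental form is bounded in $L^p$ in terms of the mass, for every $p<2$. We also bound its derivatives and prove a Minkowski estimate with arbitrary polynomial precision. The range $p<2$ is optimal in every codimension at least two, where even a weak $L^2$ bound fails.

## 1. Introduction

Let $2\le m<n$, and let $g$ be a smooth Riemannian metric on an open set $U\subset\mathbb R^n$. A *minimizer* in $(U,g)$ is an integer rectifiable $m$-current $T$ with $\partial T=0$ in $U$, whose $g$-mass cannot be decreased locally by adding a compactly supported integral cycle. We write $A=A_T$ for the second fundamental form of its regular set $\operatorname{Reg}T$. Curvature integrals are taken over $\operatorname{Reg}T$, which has full measure. Balls $\mathbf B_r(X)$, distances and the mass measure $\|T\|$ are Euclidean, and $\delta$ is the Euclidean metric.

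### Previous results

For $n=m+1$, Cheeger and Naber [CN] bounded $A$, and the inverse of the regularity scale, in $L^p$ for all $p<7$. Naber and Valtorta [NV] improved this to the sharp weak $L^7$ bound.

The quantitative stratification theorems of [CN, NV] hold in every codimension. To obtain curvature bounds from them, one needs a minimizer close to a plane to be smooth. In higher codimension this is false, because of branch points. The state of knowledge there is as follows.

- The singular set has dimension at most $m-2$, by Almgren [A] and De Lellis–Spadaro [DS3, DS4]. Its rectifiability and finer structure are due to De Lellis–Minter–Skorobogatova [DMS] and Krummel–Wickramasekera [KW]. The a priori higher integrability estimate of [DS3] concerns first derivatives.
- For minimizers modulo 2, planes of higher multiplicity do not occur. There [NV] gives a weak $L^2$ bound for $A$, which Lihn [L] recently improved to $L^2$.
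- For integral currents, Liu [Liu] showed that the mass does not bound $\int|A|^2$.

To my knowledge, no a priori bound for $\int|A|^p$ was known for area-minimizing integral currents of higher codimension, for any $p>0$.

### New results

Let $(H_k)$ denote the following hypothesis: $T$ is a minimizer in $(\mathbf B_2,g)$, and
$$\Lambda^{-1}\delta\le g\le\Lambda\delta,\qquad \|g\|_{C^{k+5}(\mathbf B_2)}\le\Lambda,\qquad \|T\|(\mathbf B_2)\le\Lambda .$$

**Theorem 1.** *Let $k\ge0$ and $0<p<2$. Under $(H_k)$,*
$$\int_{\mathbf B_1}|\nabla^kA|^{p/(k+1)}\,d\|T\|\le C(n,k,p,\Lambda).$$
*In particular, $\int_{\mathbf B_1}|A|^p\,d\|T\|\le C(n,p,\Lambda)$ under $(H_0)$.*

In higher codimension the regularity scale of [CN] satisfies no a priori estimate (Proposition 4). The estimates of [CN] do have counterparts if one allows an error of arbitrarily high order.

Call $X\in\operatorname{spt}T$ **$(r,\eta)$-regular** if the connected component of $X$ in $\operatorname{spt}T\cap\mathbf B_r(X)$ lies within distance $\eta r$ of a smooth $g$-minimal graph $M$ with $|A_M|\le1/r$. The graph is required to have slope at most 1 over a ball of radius $2r$ in an affine $m$-plane. The *regularity scale of order $N$* is
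$$r_N(X)=\sup\{s\in[0,1]:\ X\text{ is }(r,(r/s)^N)\text{-regular for all }0<r<s\}.$$

**Theorem 2.** *Assume $(H_0)$.*

*(a) For $\beta,r,\eta\in(0,1)$, the points of $\operatorname{spt}T\cap\mathbf B_1$ that are not $(r,\eta)$-regular can be covered by $C(n,\beta,\Lambda)\,\eta^{-\beta}r^{2-m-\beta}$ balls of radius $r$. Hence their $r$-neighborhood has volume at most $C\eta^{-\beta}r^{n-m+2-\beta}$.*

*(b) For every $N\ge1$ and $0<p<2$, we have $\int_{\mathbf B_1}r_N^{-p}\,d\|T\|\le C(n,N,p,\Lambda)$.*

**Corollary 3.** *Let $g=\delta$ and $0<p<2$.*

*(a) Every minimizer is a curvature varifold in the sense of Hutchinson [H], with $A\in L^p_{\rm loc}$.*

*(b) If minimizers $T_j$ with locally bounded masses converge to $T$, then $|A_{T_j}|^p\|T_j\|\to|A_T|^p\|T\|$ as Radon measures, whatever the multiplicity of $T$.*

**Proposition 4 (sharpness).** *Let $n-m\ge2$ and $g=\delta$. For some $\Lambda=\Lambda(m)$, the following hold among minimizers satisfying $(H_0)$.*

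*(a) The quantity $\sup_{\lambda>0}\lambda^2\|T\|(\mathbf B_1\cap\{|A|>\lambda\})$ is unbounded, even for smooth $T$.*

*(b) For each $r\in(0,1)$ there is a smooth $T$, with support meeting $\mathbf B_{1/2}$, that has no $(r,0)$-regular point in $\mathbf B_1$.*

*(c) The dimension $m-2$ in Theorem 2(a) cannot be lowered.*

### Method

Suppose that, in a ball of radius $r$, a piece of $T$ lies within $hr$ of a smooth minimal disc. We give it the weight
$$r^{m-p}h^q,\qquad q>0,\quad p+q<2 .$$
When $h$ is small, we blow up relative to the disc. If all sheets of the limit coincide, a better disc exists and $h$ drops by an arbitrarily large factor. Otherwise the sheets all meet only on a set of codimension two. That set can be covered with small total weight, and away from it the current disconnects into pieces of lower multiplicity. Iterating gives a tree of balls with bounded total weight. Since $q$ can be arbitrarily small, this controls approximation to every order.

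The use of minimal discs instead of planes comes from Brena–De Lellis–Franceschini [BDF]. The competitor argument in Section 3 adapts [DS3]. Height bounds relative to unions of planes, related to Proposition 7, appear in [KW, DMS]. Iterating a covering obtained by compactness is in the spirit of Han–Hardt–Lin [HHL].

## 2. Notation and results used

Put $d=n-m$ and write $X=(x,z)\in\mathbb R^m\times\mathbb R^d$, with $\pi(X)=x$. Balls in $\mathbb R^m$ are denoted $B_r(x)$. Set $\mathbf C_r=B_r\times\mathbb R^d$ and $\omega_m=|B_1|$.

For an integer $Q\ge1$, a *$Q$-current over a ball $B$* is an integer rectifiable current $T$ in $B\times\mathbb R^d$ with finite mass, bounded support, no boundary, and $\pi_\#T=Q[\![B]\!]$. Let $\xi$ be its unit orientation, and let $\xi_0=dx(\xi)$, where $dx=dx^1\wedge\dots\wedge dx^m$. Its *excess measure* is
$$e_T(U)=\|T\|(U\times\mathbb R^d)-Q|U|=\int_{U\times\mathbb R^d}(1-\xi_0)\,d\|T\|.$$

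Besides slicing, the constancy theorem, the isoperimetric inequality and Schauder theory, we use the following results.

**(F1) Compactness and monotonicity** [F, S]. Let $g_j\to\delta$ in $C^2$, and let $T_j$ be minimizers in $(U,g_j)$ with locally bounded masses. A subsequence converges to a Euclidean minimizer. The mass measures converge, and the supports converge locally in the Hausdorff sense. Uniformly for $s\le t\le1$ and $\mathbf B_t(X)\subset U$,
$$s^{-m}\|T_j\|(\mathbf B_s(X))\le(1+o(1))\,t^{-m}\|T_j\|(\mathbf B_t(X)).$$
In particular, $\|T_j\|(\mathbf B_t(X))\ge ct^m$ if $X\in\operatorname{spt}T_j$. Under $(H_0)$, monotonicity also gives $\|T\|(\mathbf B_s(X))\le C(n,\Lambda)s^m$ for balls contained in $\mathbf B_{3/2}$.

**(F2) Almgren's theorem** [A, DS3, DS4]. The singular set of a minimizer is relatively closed and has Hausdorff dimension at most $m-2$.

**(F3) $Q$-valued maps** [DS1]. Let $\mathcal A_Q$ be the space of unordered $Q$-tuples in $\mathbb R^d$. There are a bi-Lipschitz embedding $\iota$ of $\mathcal A_Q$ into a Euclidean space and a Lipschitz retraction $\varrho$ onto its image. Lipschitz maps into $\mathcal A_Q$ extend with comparable Lipschitz constant. Rellich's theorem holds, and $\operatorname{Dir}(u,U)=\int_U|Du|^2$ is weakly lower semicontinuous. Dir-minimizers with given boundary values exist and are continuous in the interior. For a Dir-minimizer $u$ on $B_r$:

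- If $u|_{\partial B_r}\in W^{1,2}$, then $\operatorname{Dir}(u,B_r)\le C_*r\operatorname{Dir}(u,\partial B_r)$, where $C_*=C_*(m,d,Q)$ satisfies $1/C_*>m-2$ [DS1, Proposition 3.10].
- Either $u=Q[\![\zeta]\!]$ with $\zeta$ harmonic, or the set where all $Q$ values coincide has Hausdorff dimension at most $m-2$ [DS1, Theorem 0.11 and Proposition 3.22].

**(F4) Graphs and approximation.** A Lipschitz $Q$-valued map $f$ defines a $Q$-current $\mathbf G_f$. If $\operatorname{Lip}f$ is small, then [DS2]
$$e_{\mathbf G_f}(U)=\big(\tfrac12+O((\operatorname{Lip}f)^2)\big)\operatorname{Dir}(f,U).$$
The next two statements are from [DS3, Section 2]. They hold for every $Q$-current $T$ over $B_4$, with no minimality assumption.

- If $e_T(B_4)\le E$ and $CE<t<1$, there are $f:B_3\to\mathcal A_Q$ and $K\subset B_3$ such that $\operatorname{Lip}f\le Ct^{1/2}$, $|B_3\setminus K|\le CE/t$, and $T=\mathbf G_f$ over $K$.
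- For $\psi\in C_c^\infty(\mathbb R^d)$, define $\Phi$ by $\int_U\Phi=\int_{U\times\mathbb R^d}\psi(z)\xi_0\,d\|T\|$. Then $\Phi\in BV$ and
$$|D\Phi|(U)\le C\|D\psi\|_\infty\big(e_T(U)\,\|T\|(U\times\mathbb R^d)\big)^{1/2}.\tag{1}$$

## 3. Almost minimizers of the excess

Call a $Q$-current over $B$ **$(a,b)$-minimizing** if
$$e_T(U)\le(1+a)\,e_{T+R}(U)+b|U|$$
for every open ball $U\subset B$ and every integral cycle $R$ compactly supported in $U\times\mathbb R^d$. This property is preserved by dilations and by restriction to smaller balls. For a sequence $T_j$ we write $e_j=e_{T_j}$.

**Lemma 5 (comparison).** *Let $0<E_j\to0$. Let $T_j$ be $(o(1),o(E_j))$-minimizing $Q$-currents over $B_4$ with $e_j(B_4)\le E_j$. For large $j$ there are Lipschitz maps $f_j:B_3\to\mathcal A_Q$ and Borel sets $K_j\subset B_3$ such that:*

*(a) $T_j=\mathbf G_{f_j}$ over $K_j$, and $|B_3\setminus K_j|\to0$.*

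*(b) $\frac12\operatorname{Dir}(f_j,U)\le e_j(U)+o(E_j)$, uniformly over Borel sets $U\subset B_3$.*

*(c) Fix $r<3$. If $v_j\in W^{1,2}(B_3,\mathcal A_Q)$ equals $f_j$ outside $B_r$ and $\operatorname{Dir}(v_j,B_3)=O(E_j)$, then*
$$e_j(B_r)\le\tfrac12\operatorname{Dir}(v_j,B_r)+o(E_j).$$

*Proof.* We drop the index $j$ and put $\gamma=1/(2m)$.

*Truncation.* Suppose $\operatorname{Dir}(v,B_3)=O(E)$, and let $\mathcal M$ be the maximal function of $|Dv|1_{B_3}$. Then
$$\int_0^\infty\lambda^2|\{\mathcal M>\lambda\}|\,\frac{d\lambda}\lambda=O(E).$$
Hence some $\lambda\in[E^{\gamma/2},E^{\gamma/4}]$ satisfies $\lambda^2|\{\mathcal M>\lambda\}|=O(E/|\log E|)$. Up to a null set, $v$ is $C\lambda$-Lipschitz on $\{\mathcal M\le\lambda\}$. Extending from this set gives a map $\hat v$ with
$$\operatorname{Lip}\hat v\le CE^{\gamma/4},\qquad|\{\hat v\ne v\}|\le E^{1-\gamma},\qquad\operatorname{Dir}(\hat v,\{\hat v\ne v\})=o(E).\tag{2}$$

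*Proof of (a) and (b).* Apply (F4) with $t=E^{\gamma/4}$ to obtain $f^0$ and $K^0$. Then $\operatorname{Dir}(f^0,B_3)=O(E)$. Let $f$ be the truncation of $f^0$, and let $K=K^0\cap\{f=f^0\}$. Then $|B_3\setminus K|\le CE^{1-\gamma}$, and
$$\operatorname{Dir}(f,B_3\setminus K)\le CE^{\gamma/2}E^{1-\gamma/4}+o(E)=o(E).$$
Together with the expansion of $e_{\mathbf G_f}$ over $K$, this proves (a) and (b).

*Proof of (c).* Put $Z=\mathbf G_{\hat v}-T$ in $\mathbf C_3$. Outside $\mathbf C_r$, this current is carried over $(B_3\setminus K)\cup\{\hat v\ne v\}$. So its mass there is at most $CE^{1-\gamma}$. By slicing, there is $s\in(r,(r+3)/2)$ such that $\partial(Z\llcorner\mathbf C_s)$ is an integral cycle of mass at most $C_rE^{1-\gamma}$.

The isoperimetric inequality, followed by projection onto $\overline{\mathbf C}_s$, fills this cycle by a compactly supported integral current $W$ in $\overline{\mathbf C}_s$ with
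$$\mathbf M(W)\le C_rE^{(1-\gamma)m/(m-1)}=o(E).$$
Use the cycle $R=Z\llcorner\mathbf C_s-W$ and the ball $U=B_3$. After cancelling $e_T(B_3\setminus B_s)$, almost minimality and (2) give
$$e_T(B_s)\le e_{\mathbf G_{\hat v}}(B_s)+o(E)\le\tfrac12\operatorname{Dir}(v,B_s)+o(E).$$
Now subtract (b) on $B_s\setminus B_r$, where $v=f$. ∎

**Lemma 6 (decay).** *There are $\alpha,\theta,\varepsilon_0\in(0,1)$, depending on $m,d,Q$, with the following property. Let $0<E\le\varepsilon_0$, and let $T$ be an $(\varepsilon_0,\varepsilon_0E)$-minimizing $Q$-current over $B_R(x)$ with $e_T(B_R(x))\le ER^m$. Then*
$$e_T(B_{\theta R}(x))\le\theta^{m-2+2\alpha}ER^m .$$

*Proof.* Choose $\alpha$ with $m-2+2\alpha<1/C_*$. Then choose $\theta<1/4$ with $(4\theta)^{1/C_*}<\theta^{m-2+2\alpha}$. If no $\varepsilon_0$ works, rescaling gives a sequence as in Lemma 5 with $e_j(B_{4\theta})>\theta^{m-2+2\alpha}E_j$.

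Put $D_j(r)=\operatorname{Dir}(f_j,B_r)/(2E_j)$. Along a subsequence, $D_j$ converges pointwise on $(0,3)$ to a nondecreasing function $D\le1$. By (b), and by (c) with $v_j=f_j$, we also have $e_j(B_r)/E_j\to D(r)$.

Next apply (c) with $v_j$ equal, in $B_r$, to a Dir-minimizer with the boundary values of $f_j$. By (F3), for almost every $r$,
$$D(r)\le C_*r\liminf_jD_j'(r)\le C_*rD'(r).$$
The second inequality follows from Fatou's lemma on intervals and Lebesgue differentiation. The singular part of the derivative of $D$ is nonnegative, so $r^{-1/C_*}D(r)$ is nondecreasing. Thus $D(4\theta)\le(4\theta)^{1/C_*}$, a contradiction. ∎

**Proposition 7 (blow-up).** *Let $0<h_j\to0$. Let $T_j$ be $(o(1),o(h_j^2))$-minimizing $Q$-currents over $B_5$, with bounded masses and with supports in $\{|z|\le2h_j\}$. Suppose that, for some $c>0$,*
$$\|T_j\|(\mathbf B_s(X))\ge cs^m\qquad(X\in\operatorname{spt}T_j\cap\mathbf C_3,\ s\le1).$$
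*After passing to a subsequence, there is a continuous, locally Dir-minimizing map $u=\sum_i[\![u^i]\!]:B_3\to\mathcal A_Q$ such that:*

*(i) For $\psi\in C_c^\infty(\mathbb R^d)$, uniformly over Borel sets $U\subset B_3$,*
$$\int_{U\times\mathbb R^d}\psi(z/h_j)\,\xi_0\,d\|T_j\|\to\int_U\sum_i\psi(u^i).$$

*(ii) If $(x_j,z_j)\in\operatorname{spt}T_j$, $x_j\to x\in B_3$ and $z_j/h_j\to z_*$, then $z_*$ is one of the values of $u(x)$.*

*Proof.* **Step 1: $e_j(B_4)\le Ch_j^2$.** Drop the index $j$. We claim that, for $4\le r<s\le5$,
$$e(B_r)\le Ce(B_s\setminus B_r)+Ch^2(s-r)^{-2}.\tag{3}$$
If $s-r\le8h$, this follows from the mass bound. Otherwise take a smooth function $0\le\chi\le1$ that vanishes on $B_r$, equals 1 outside a compact subset of $B_s$, and satisfies $|D\chi|\le4/(s-r)$. Compare $T$ with $F_\#T$, where $F(x,z)=(x,\chi(x)z)$.

Over $B_r$ the competitor is $Q[\![B_r]\!]$, which has no excess. Elsewhere, with $\mathbf e=e_1\wedge\dots\wedge e_m$,
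$$(\Lambda_mDF)\xi=\xi_0\mathbf e+\xi',\qquad\xi'\perp\mathbf e,\qquad|\xi'|^2\le C(1-\xi_0)+Ch^2(s-r)^{-2}.$$
It follows that
$$|(\Lambda_mDF)\xi|-\xi_0\le C(1-\xi_0)+Ch^2(s-r)^{-2}.$$
Indeed, the left side is at most $|\xi'|^2$ when $\xi_0\ge1/2$, and it is bounded in all cases. Integrating and using almost minimality proves (3).

Adding $Ce(B_r)$ to both sides of (3) gives $e(B_r)\le\vartheta e(B_s)+Ch^2(s-r)^{-2}$ with $\vartheta<1$. The standard iteration lemma [G, Lemma 6.1] yields $e(B_4)\le Ch^2$.

**Step 2: the limit.** Apply Lemma 5 with $E_j=Ch_j^2$, and put $u_j=f_j/h_j$. These maps have bounded energy, and their values have norm at most 2 almost everywhere on $K_j$. By Poincaré's inequality and Rellich's theorem, a subsequence converges in $L^2$ to some $u\in W^{1,2}(B_3,\mathcal A_Q)$.

The part of the left side of (i) over $K_j$ equals $\int_{U\cap K_j}\sum_i\psi(u_j^i)$. The mass of $T_j$ over $B_3\setminus K_j$ tends to zero. This proves (i).

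Let $v\in W^{1,2}(B_3,\mathcal A_Q)$ equal $u$ outside $B_r$, where $r<3$, and let $\tau>0$. By the pigeonhole principle there are $r<s<t<3$ such that, for infinitely many $j$,
$$\operatorname{Dir}(u_j,B_t\setminus B_s)+\operatorname{Dir}(u,B_t\setminus B_s)\le\tau .$$
Take a cutoff $\chi$ equal to 0 on $B_s$ and to 1 outside $B_t$, and set
$$v_j=\iota^{-1}\varrho\big((1-\chi)\,\iota v+\chi\,\iota u_j\big).$$
For those $j$, $L^2$ convergence gives $\operatorname{Dir}(v_j,B_t\setminus B_s)\le C\tau+o(1)$. Lemma 5(b) and (c), applied to $h_jv_j$, give
$$\operatorname{Dir}(u_j,B_t)\le\operatorname{Dir}(v,B_s)+C\tau+o(1).$$
By lower semicontinuity, $\operatorname{Dir}(u,B_r)\le\operatorname{Dir}(v,B_r)+C\tau$. So $u$ is locally Dir-minimizing, and therefore continuous.

**Step 3: proof of (ii).** Fix $\tau>0$. Apply Lemma 6 successively on the balls $B_{\theta^i}(x_j)$, with $E=Ch_j^2\theta^{i(2\alpha-2)}$. As long as $\theta^i\ge\tau h_j$, these values of $E$ lie between $h_j^2$ and $C_\tau h_j^{2\alpha}$. The lemma therefore applies for large $j$, and gives
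$$e_j(B_r(x_j))\le Ch_j^2r^{m-2+2\alpha}\qquad(\tau h_j\le r\le1).\tag{4}$$
In particular, $e_j(B_r(x_j))=o(r^m)$ uniformly in this range.

Choose a smooth $0\le\psi\le1$ equal to 1 on $\{|z-z_*|\le2\tau\}$ and supported in $\{|z-z_*|<3\tau\}$. Let $\Phi_j$ be the function associated in (F4) with $T_j$ and $\psi(\cdot/h_j)$. Let $\bar\Phi_j(r)$ be its average over $B_r(x_j)$.

For large $j$, we have $\psi(z/h_j)=1$ on $\mathbf B_{\tau h_j}((x_j,z_j))$. Since $\psi\xi_0\ge\psi-(1-\xi_0)$, the lower mass bound and (4) give
$$\bar\Phi_j(\tau h_j)\ge c/\omega_m-o(1).$$
By (1) and (4), $|D\Phi_j|(B_r(x_j))\le C_\tau r^{m-1+\alpha}$ for $\tau h_j\le r\le1$. Summing Poincaré's inequality over dyadic radii gives, for each small fixed $\rho$,
$$\bar\Phi_j(\rho)\ge c/\omega_m-o(1)-C_\tau\rho^\alpha .$$
Let $j\to\infty$, using (i), and then let $\rho\to0$, using the continuity of $u$. We obtain $\sum_i\psi(u^i(x))>0$. So $u(x)$ has a value within $3\tau$ of $z_*$, and $\tau$ was arbitrary. ∎

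## 4. Minimal graphs as reference surfaces

Fix an integer $\ell\ge3$. Write $\|\cdot\|_*$ for the $C^{\ell,1/2}$ norm and put $[g]=\|g-\delta\|_{C^{\ell+2}(\mathbf B_8)}$, using rotation-invariant norms. A function is called *$g$-minimal* if its graph is.

The minimal surface operator is a $C^1$ map of $(g,\varphi)\in C^{\ell+2}\times C^{\ell,1/2}$ into $C^{\ell-2,1/2}$, near $(\delta,0)$. Its derivative in $\varphi$ at that point is the Laplacian. The implicit function theorem gives the following.

**(S)** For $R\in\{2,7\}$ and $(g,\psi)$ near $(\delta,0)$, there is a unique small $g$-minimal function $\mathcal S_R(g,\psi)\in C^{\ell,1/2}(\overline B_R,\mathbb R^d)$ with boundary values $\psi$. The map $\mathcal S_R$ is $C^1$, and $D_\psi\mathcal S_R(\delta,0)$ is harmonic extension.

The next lemma flattens a minimal graph. Its additive error is a small multiple of $h^2$, however small $h$ is compared with the curvature of the graph.

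**Lemma 8 (flattening).** *Let $a>0$ be small. Suppose $[g]\le a$, and let $\varphi:\overline B_7\to\mathbb R^d$ be $g$-minimal with $\|\varphi\|_*\le a$. Let $T$ be a minimizer in $(\mathbf B_8,g)$ whose support in $\mathbf B_6$ lies within distance $h\le a$ of the graph of $\varphi$. Put*
$$\Psi(x,z)=(x,z+\varphi(x)),\qquad\tilde T=(\Psi^{-1})_\#\big(T\llcorner(\mathbf B_6\cap\mathbf C_5)\big).$$
*Then $\tilde T$ is supported in $\{|z|\le2h\}$ and has no boundary in $\mathbf C_5$. If $\pi_\#\tilde T=Q[\![B_5]\!]$ with $Q\ge1$, then $\tilde T$ is $(Ca,CQah^2)$-minimizing.*

*Proof.* The height bound holds because $\varphi$ has slope at most 1. There is no boundary because $\operatorname{spt}T\cap\mathbf B_6\cap\mathbf C_5$ stays away from $\partial\mathbf B_6$.

The metric $\tilde g=\Psi^*g$ satisfies $\|\tilde g-\delta\|_{C^2}\le Ca$ on $B_5\times\{|z|\le1\}$, and $\{z=0\}$ is $\tilde g$-minimal. Let $\mathcal L(x,z,P)$ be the $\tilde g$-area integrand for graphs, and put $c^i_\mu(x)=\partial_{P^\mu_i}\mathcal L(x,0,0)$. Minimality says that $\partial_ic^i_\mu=\partial_{z^\mu}\mathcal L(x,0,0)$. Consider the closed form
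$$\Omega=\mathcal L(x,0,0)\,dx+d\big(z^\mu c^i_\mu\;e_i\lrcorner\,dx\big).$$
Its value on $\bigwedge_i(e_i+Pe_i)$ is exactly the first-order Taylor polynomial of $\mathcal L(x,\cdot,\cdot)$ at $(0,0)$.

For fixed $x$, consider the function
$$\Delta(z,\xi)=|\xi|_{\tilde g}-\Omega(\xi)-(1-\xi_0)$$
of $z$ and of the Euclidean unit simple $m$-vector $\xi$. It vanishes, together with its differential, at $(0,\mathbf e)$. Its $C^2$ norm is at most $Ca$. Since $|\xi-\mathbf e|^2=2(1-\xi_0)$,
$$|\Delta(z,\xi)|\le Ca\,(|z|^2+1-\xi_0).$$
Let $S$ be any $Q$-current supported in $\{|z|\le2h\}$, and write $S_U=S\llcorner(U\times\mathbb R^d)$. Integrating the last bound gives
$$\mathbf M_{\tilde g}(S_U)-S_U(\Omega)=(1+O(a))\,e_S(U)+O(Qah^2)|U|.\tag{5}$$

Now let $R$ be an integral cycle compactly supported in $U\times\mathbb R^d$. The nearest-point projection onto $\{|z|\le2h\}$ fixes $\tilde T$, preserves $x$, and does not increase Euclidean mass. So we may assume that $R$ is supported in this set. Since $\Omega$ is exact, $R(\Omega)=0$. The lemma follows from the $\tilde g$-minimality of $\tilde T$ and from (5), applied to $\tilde T$ and $\tilde T+R$. ∎

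A **$\kappa$-disc** is the graph, in some orthonormal coordinates centered at 0, of a $g$-minimal function $\varphi:\overline B_7\to\mathbb R^d$ with $\|\varphi\|_*\le\kappa$. When we rescale by $Y\mapsto(Y-X)/r$, the new metric has coefficients $g(X+r\,\cdot)$. This preserves minimality, and it does not increase $[g]$ if $\mathbf B_{8r}(X)\subset\mathbf B_8$. We record how discs rescale.

**(R)** There is $r_*=r_*(n,\ell)\le1/100$ with the following property for small $\kappa$. Let $M$ be a $g$-minimal graph over $\overline B_2$ with norm at most $2\kappa$. Suppose $X\in\mathbf B_{3/2}$, $r\le r_*$ and $\operatorname{dist}(X,M)\le r_*\kappa r$. Then $(M-X)/r$ contains a $\kappa$-disc which includes all of $((M-X)/r)\cap\mathbf B_7$.

To see this, write $(M-X)/r$ as a graph over the linear plane parallel to its tangent plane at the point nearest to 0. On $\overline B_7$, this graph has norm at most $C(\kappa r+\operatorname{dist}(X,M)/r)$.

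## 5. The covering step

Let $\mathcal C(\Theta,\sigma)$ be the class of pairs $(g,T)$ such that $[g]\le\sigma$, $T$ is a minimizer in $(\mathbf B_8,g)$, $0\in\operatorname{spt}T$, and
$$\|T\|(\mathbf B_s(X))\le\Theta\,\omega_ms^m\qquad\text{whenever }\mathbf B_s(X)\subset\mathbf B_8 .$$
This class is empty if $\Theta<1$.

Given $\kappa$ and $0<h<1$, call the pair **$h$-flat** if $\operatorname{spt}T\cap\mathbf B_6$ lies within distance $h$ of a specified $\kappa$-disc, called *its disc*. By convention, every pair is 1-flat.

A **piece** of $T$ is a triple $(S,X,r)$ with $\mathbf B_{8r}(X)\subset\mathbf B_6$, where $S$ is the restriction of $T$ to a relatively open and closed subset of $\operatorname{spt}T\cap\mathbf B_{8r}(X)$ containing $X$. The current $S$ has no boundary in this ball. It is a minimizer there, because the masses of $S$ and $T-S$ add. So the rescaled piece again belongs to $\mathcal C(\Theta,\sigma)$. Flatness and class membership of a piece always refer to its rescaling.

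**Proposition 9.** *Let $\Theta_0\ge1$, and let $p,q>0$ satisfy $p+q<2$. There are $\kappa,\varepsilon,\sigma\in(0,1)$ and $L\ge2$, with $\kappa$ as small as we wish, such that the following holds.*

*Let $\Theta\le\Theta_0$, and let $(g,T)\in\mathcal C(\Theta,\sigma)$ be $h$-flat, where $0<h\le1$. Then there are at most $L$ pieces $(S_i,X_i,r_i)$, with $1/L\le r_i\le1/2$, and numbers $0<h_i\le\min\{1,Lh\}$, such that:*

*(a) The $i$-th piece is $h_i$-flat, and the sets $\operatorname{spt}S_i\cap\mathbf B_{r_i}(X_i)$ cover $\operatorname{spt}T\cap\mathbf B_1$.*

*(b) The pieces that do not belong to $\mathcal C(\Theta-\frac12,\sigma)$ satisfy*
$$\sum r_i^{m-p}h_i^q\le\tfrac12h^q .$$

*(c) Suppose $h\le\varepsilon$, and let the disc of $T$ be the graph of $\varphi$. Then all $h_i<1$. The discs of the pieces, scaled back, lie in the graph of a $g$-minimal function $\varphi'$ on $\overline B_2$ with $\|\varphi'-\varphi\|_*\le Lh$.*

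*Proof.* **The range $h\le\varepsilon$.** We show that the choice
$$\kappa=1/j,\qquad\varepsilon=\sigma=j^{-2},\qquad L=j$$
works in this range for all large $j$. Otherwise there are counterexamples $(g_j,T_j,\Theta_j,h_j)$ along a sequence $j\to\infty$. Rotate so that their discs are graphs of functions $\varphi_j$ over $\overline B_7\subset\mathbb R^m$. We pass to subsequences freely.

By (F1) and the constancy theorem, $T_j\to Q[\![B_6]\!]$ in $\mathbf B_6$, with $Q\ne0$. Reversing orientations if necessary, we have $1\le Q\le\liminf\Theta_j$. For large $j$, the flattened currents $\tilde T_j$ of Lemma 8 are therefore $Q$-currents. They satisfy the hypotheses of Proposition 7, by Lemma 8 with $a=1/j$ and by (F1). Let $u$ be the limit, and apply the dichotomy in (F3) on $B_{5/2}$.

In both cases below, the number of pieces and their radii are independent of $j$. Since $h_j\le j^{-2}=o(\kappa)$, (R) applies to them for large $j$.

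*Case 1: $u=Q[\![\zeta]\!]$ with $\zeta$ harmonic.* By (S),
$$\varphi_j':=\mathcal S_2\big(g_j,(\varphi_j+h_j\zeta)|_{\partial B_2}\big)=\varphi_j+h_j\zeta+o(h_j)\quad\text{in }C^{\ell,1/2}(\overline B_2).$$
By Proposition 7(ii), $\operatorname{spt}T_j\cap\mathbf B_2$ lies within $o(h_j)$ of the graph of $\varphi'_j$.

Cover $\overline B_1$ by finitely many balls $B_{r_*/2}(y_i)$ with $y_i\in\overline B_1$. Choose points $X_{i,j}\in\operatorname{spt}T_j$ converging to $(y_i,0)$. As pieces, take the full restrictions of $T_j$ to $\mathbf B_{8r_*}(X_{i,j})$. By (R), they are $o(h_j)$-flat, with discs in the graph of $\varphi_j'$. So (a)–(c) hold for large $j$, a contradiction.

*Case 2: the set $Z$ where all values of $u$ coincide has dimension at most $m-2$.* The set $Z\cap\overline B_1$ is compact, and $m-p-q>m-2$. So it has a finite cover by balls $B_{r_i/2}(y_i)$ with
$$y_i\in\overline B_1,\qquad r_i\le r_*,\qquad\sum r_i^{m-p-q}\le\tfrac12 .$$
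For each such ball, take as a piece the full restriction of $T_j$, with radius $r_i$ and with center in $\operatorname{spt}T_j$ converging to $(y_i,0)$. By (R), this piece is $(h_j/r_i)$-flat, with disc in the graph of $\varphi_j$. These pieces satisfy
$$\sum r_i^{m-p}(h_j/r_i)^q\le\tfrac12h_j^q .$$

Now let $y\in\overline B_1\setminus Z$, and put $Y=(y,0)$. Write $u(y)=\sum_lQ_l[\![z_l]\!]$ with distinct points $z_l$, so that $1\le Q_l\le Q-1$. Choose $\tau>0$ so that the closed $\tau$-balls about the $z_l$ are disjoint. By the continuity of $u$ and Proposition 7(ii), there is $\rho\le r_*$ such that, for large $j$, the support of $\tilde T_j$ over $B_\rho(y)$ lies in the disjoint union
$$\bigcup_l\{|z-h_jz_l|<\tau h_j\}.$$

This splits $T_j\llcorner\mathbf B_\rho(Y)$ into minimizers $T_j^l$ with disjoint supports. By Proposition 7(i), $T_j^l\to Q_l[\![B_\rho(y)]\!]$. Apply the mass convergence and the monotonicity in (F1), with $t=\rho/3$. Uniformly over balls $\mathbf B_s(X)\subset\mathbf B_{\rho/3}(Y)$, we obtain for large $j$
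$$\frac{\|T_j^l\|(\mathbf B_s(X))}{\omega_ms^m}\le Q_l+o(1)\le\Theta_j-\tfrac12 .$$
Put $r=\rho/30$. For each $l$, take the piece given by $T^l_j$, with radius $r$ and with center in $\operatorname{spt}T^l_j$ converging to $Y$. These pieces belong to $\mathcal C(\Theta_j-\frac12,\sigma)$. By (R), they are $(h_j/r)$-flat, with discs in the graph of $\varphi_j$.

Finitely many of the balls $B_{r/2}(y)$ cover $\overline B_1\setminus\bigcup_iB_{r_i/2}(y_i)$. The resulting finite family of pieces satisfies (a)–(c) for large $j$, with $\varphi'=\varphi_j$. This is again a contradiction.

**The range $h>\varepsilon$.** Fix $\kappa$ and $\varepsilon$ from the first part, with $\kappa$ small enough for (S). Suppose there are counterexamples with $h_j>\varepsilon$, $\sigma=1/j$ and $L=j$. By (F1), we may assume that $T_j$ converges to a Euclidean minimizer $T$.

By (F2), $\operatorname{Sing}T\cap\overline{\mathbf B}_1$ has a finite cover by balls $\mathbf B_{r_i/2}(Y_i)$ centered on it, with
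$$r_i\le r_*,\qquad\sum r_i^{m-p}\le\varepsilon^q/4 .$$
Assign $h_i=1$ to these balls.

Cover the rest of $\operatorname{spt}T\cap\overline{\mathbf B}_1$ by finitely many balls $\mathbf B_{r_i/2}(Y_i)$ centered at regular points. Choose their radii $r_i\le r_*$ so small that $(\operatorname{spt}T-Y_i)/r_i$ agrees in $\mathbf B_7$ with a Euclidean $(\kappa/2)$-disc.

For all these balls, take as pieces the full restrictions of $T_j$, with radii $r_i$ and with centers in $\operatorname{spt}T_j$ converging to $Y_i$. By (S), each of the Euclidean discs is a limit of $\kappa$-discs for the rescaled metrics $g_j$. Since supports converge, the pieces at regular points are $o(1)$-flat. The sum in (b), taken over all pieces, is therefore at most $\varepsilon^q/4+o(1)\le h_j^q/2$. Thus (a) and (b) hold for large $j$, and (c) is vacuous. This is a contradiction.

Finally, take the smaller $\sigma$ and the larger $L$ from the two ranges. ∎

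## 6. Proofs of the main results

### The tree

Start with an $h$-flat pair $(g,T)\in\mathcal C(\Theta_0,\sigma)$, called the *root*, and apply Proposition 9 repeatedly. A piece receives the parameter $\Theta-\frac12$ if it belongs to that class. Otherwise it keeps the parameter $\Theta$ of its parent.

This produces a tree of nodes $\nu=(S_\nu,X_\nu,r_\nu,h_\nu)$, which we express in the coordinates of the root. The root has radius 1. When $h_\nu<1$, let $M_\nu$ be the disc of $\nu$ in these coordinates. Each $\operatorname{spt}S_\nu$ is open and closed in $\operatorname{spt}T\cap\mathbf B_{8r_\nu}(X_\nu)$.

Every $X\in\operatorname{spt}T\cap\mathbf B_1$ has a *chain*: an infinite branch of nodes, starting at the root, with $X\in\operatorname{spt}S_\nu\cap\mathbf B_{r_\nu}(X_\nu)$ for each of them. Consecutive radii in a chain have ratio in $[1/L,1/2]$.

The main estimate is
$$\sum_\nu r_\nu^{m-p}h_\nu^q\le Ch^q.\tag{6}$$
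To prove it, call $r_\nu^{m-p}h_\nu^q$ the weight of $\nu$. For a node with parameter $\Theta$, divide the total weight of its subtree of depth $J$ by its own weight. Let $W_J(\Theta)$ be the supremum of these ratios, or 0 if there is no such node. Then $W_0\le1$, and $W_J(\Theta)=0$ for $\Theta<1$. Proposition 9 gives
$$W_{J+1}(\Theta)\le1+\tfrac12W_J(\Theta)+L^{1+q}\,W_J(\Theta-\tfrac12).$$
Induction on $\Theta$, in steps of $\frac12$, bounds $W_J(\Theta_0)$ independently of $J$. This proves (6).

Now suppose $Nq\le p$, and let $0<s\le1$. Call a node *$s$-bad* if $r_\nu\le s$ and $h_\nu>\varepsilon(r_\nu/s)^N$. For such a node,
$$r_\nu^m\le s^p\,r_\nu^{m-p}(r_\nu/s)^{Nq}\le\varepsilon^{-q}s^p\,r_\nu^{m-p}h_\nu^q .$$
Let $\mathcal E_s$ be the union of the balls $\mathbf B_{r_\nu}(X_\nu)$ over all $s$-bad nodes. By (6) and the mass ratio bound,
$$\|T\|(\mathcal E_s)\le Cs^p.\tag{7}$$

**Lemma 10.** *Let $k=\ell-3$, and let $\kappa$ be sufficiently small. Index the chain of a point $X\in\operatorname{Reg}T\cap\mathbf B_1$ by $i=0,1,\dots$. Suppose that $h_i\le\varepsilon$ for all $i\ge i_0$. Let $P_i\in M_i$ be a point nearest to $X$, and put $a_i=|\nabla^kA_{M_i}|(P_i)$. Then*
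$$\big||\nabla^kA_T|(X)-a_{i_0}\big|\le C\sum_{i\ge i_0}h_ir_i^{-1-k},\qquad a_{i_0}\le Cr_{i_0}^{-1-k}.$$

*Proof.* The second bound follows from the definition of a disc. For the first, we may assume that the sum is finite.

Work in the rescaled coordinates of $M_i$. The quantity $|\nabla^kA|$ of a graph is a Lipschitz function of the base point and the $(k+2)$-jet, on bounded sets of jets. By Proposition 9(c), $M_{i+1}$ lies in a graph within $Lh_i$ of $M_i$ in $C^{k+3}$. The points $P_i$ and $P_{i+1}$ are both within $Ch_i$ of $X$. Scaling back gives
$$|a_{i+1}-a_i|\le Ch_ir_i^{-1-k}.$$

It remains to identify $\lim a_i$. Since $X$ is regular, for large $i$ the rescaled set $\operatorname{spt}T\cap\mathbf B_{8r_i}(X_i)$ is connected and arbitrarily close to a plane in $C^{\ell+1}$. In particular, it is the rescaled support of $S_i$. In $\mathbf B_6$ it lies within $h_i\to0$ of the rescaled $M_i$. So over $B_2$ it is a minimal graph of norm at most $C\kappa$, at vertical distance at most $2h_i$ from that disc.

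The difference of the two graph functions solves a homogeneous linear elliptic system. Its coefficients are bounded in $C^{\ell-2,1/2}$, and its principal part is close to the Laplacian. By Schauder estimates, the difference is at most $Ch_i$ in $C^{k+2}(B_{3/2})$. Hence
$$\big||\nabla^kA_T|(X)-a_i\big|\le Ch_ir_i^{-1-k}\to0 .$$
Summing the increments proves the lemma. ∎

### Reduction to a root

Assume $(H_k)$ and put $\ell=k+3$. For $X_0\in\operatorname{spt}T\cap\mathbf B_1$, use the coordinates $Y\mapsto X_0+\rho\,g(X_0)^{-1/2}Y$, and multiply the metric by $\rho^{-2}$.

By (F1), the mass ratios in these coordinates are bounded by some $\Theta_0(n,\Lambda)$, for all small $\rho$. Take the constants of Proposition 9 for this $\Theta_0$. Then fix $\rho$ so small that $[g]\le\sigma$ in these coordinates. We obtain a 1-flat root.

The unit balls of a controlled number of such roots cover $\operatorname{spt}T\cap\mathbf B_1$. It therefore suffices to prove each estimate in the unit ball of one root.

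### Proof of Theorem 1

Given $p<2$, take $N=k+2$, and choose $q>0$ with $p+q<2$ and $Nq\le p$. Let $X\notin\mathcal E_s$ be a regular point, and let $i_0$ be the first index in its chain with $r_{i_0}\le s$. Then $r_{i_0}\ge s/L$, and $h_i\le\varepsilon(r_i/s)^{k+2}$ for all $i\ge i_0$. By Lemma 10,
$$|\nabla^kA|(X)\le Cs^{-1-k}+Cs^{-2-k}\sum_{i\ge i_0}r_i\le Cs^{-1-k}.$$
So (7) gives
$$\|T\|\big(\mathbf B_1\cap\{|\nabla^kA|^{1/(k+1)}>C/s\}\big)\le Cs^p\qquad(0<s\le1).$$
This holds for every $p<2$. Integrating it, with $p$ slightly larger than the desired exponent, proves the theorem. ∎

### Proof of Theorem 2

Here $(r,\eta)$-regularity refers to the original coordinates. The change of coordinates to a root distorts distances by controlled factors. Choose $\kappa$ so small, depending on $\Lambda$, that $\kappa$-discs are graphs of slope at most 1 in the original coordinates.

Fix a sufficiently large controlled constant $K$. For $r\le1/K$, let $\nu$ be the last node in the chain of $X$ with $r_\nu\ge Kr$. Then $r_\nu<LKr$. The component in the definition of regularity lies in $\mathbf B_{2r_\nu}(X_\nu)$. It therefore lies in $\operatorname{spt}S_\nu$, since this set is open and closed. If $h_\nu<1$, the component is within $h_\nu r_\nu$ of $M_\nu$, whose curvature is at most $C/r_\nu$. Restricting $M_\nu$ to a graph over a ball of radius $2r$, we conclude that, for $\eta<1$,
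$$h_\nu\le\eta/C\quad\Longrightarrow\quad X\text{ is }(r,\eta)\text{-regular}.\tag{8}$$

(a) The claim is trivial for $r>1/K$. Otherwise take $p=2-\beta$ and $q=\beta/2$. By (6), there are at most $C\eta^{-q}r^{p-m}$ nodes with $Kr\le r_\nu<LKr$ and $h_\nu>\eta/C$. By (8), their balls cover all points that are not $(r,\eta)$-regular. Each of these balls is covered by a bounded number of balls of radius $r$.

(b) Choose $q>0$ with $p+q<2$ and $Nq\le p$. If $X\notin\mathcal E_s$ and $r\le s/(LK)$, the node above satisfies $h_\nu\le(LKr/s)^N$. By (8), $r_N(X)\ge s/C$. Now (7) gives $\|T\|(\{r_N<s/C\})\le Cs^p$ in the unit ball of the root. Integrate as in the proof of Theorem 1. ∎

### Proof of Corollary 3

(a) Let $\Pi(X)$ be the orthogonal projection onto the tangent plane at $X$. For a minimal submanifold, Hutchinson's defining identity is
$$\int\nabla^T\big[\phi(X,\Pi(X))\big]\,d\|T\|=0\qquad(\phi\in C^1_c),$$
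where $\nabla^T$ is the tangential gradient. It holds when $\phi$ is multiplied by a cutoff vanishing near $\operatorname{Sing}T$, because the multiplicity is locally constant on $\operatorname{Reg}T$.

We have $\mathcal H^{m-1}(\operatorname{Sing}T)=0$, and the mass ratios are locally bounded. So there are such cutoffs $\chi_i$ with $\chi_i\to1$ almost everywhere and $\int|\nabla\chi_i|\,d\|T\|\to0$ on the relevant compact set. By Theorem 1, $|\nabla^T\Pi|\le C|A|$ is locally integrable. Dominated convergence gives the identity for all $\phi$.

(b) By Theorem 1 with a larger exponent, the functions $|A_{T_j}|^p$ are locally uniformly integrable with respect to $\|T_j\|$. The set $\operatorname{Sing}T$ is closed and $\|T\|$-null, and $\|T_j\|\to\|T\|$. So it suffices to prove convergence near a regular point of $T$.

After a fixed rescaling and translations tending to zero, $T_j$ is an $h_j$-flat root with $h_j\to0$, whose disc is a fixed disc $M\subset\operatorname{spt}T$. Build its tree with $\ell=3$, using the exponents 1 and $1/2$ in place of $p$ and $q$. By (6), the nodes with $h_\nu>h_j^{1/2}r_\nu^2$ satisfy
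$$\sum r_\nu^m\le h_j^{-1/4}\sum r_\nu^{m-1}h_\nu^{1/2}\le Ch_j^{1/4}.$$
At regular points of $\mathbf B_1$ outside their balls, Lemma 10 applies with $i_0=0$. It shows that $|A_{T_j}|$ differs by at most $Ch_j^{1/2}$ from the value of $|A_M|$ at the nearest point of $M$. Mass convergence and uniform integrability finish the proof. ∎

## 7. Sharpness: proof of Proposition 4

As in [Liu], we use smooth minimizers converging to a double plane. Let $P$ be a complex polynomial with simple zeros. For $t>0$, put
$$\Gamma_t=\{(z,w)\in\mathbb C^2:w^2=tP(z)\},\qquad T_t=[\![\Gamma_t\times\mathbb R^{m-2}]\!]\ \text{ in }\mathbb R^{m+2}\subset\mathbb R^n.$$
The current $T_t$ is smooth and calibrated. The area of $\Gamma_t$ over $\{|z|<2\}$ is
$$8\pi+\frac t2\int_{|z|<2}\frac{|P'|^2}{|P|}.$$
Hence $\|T_t\|(\mathbf B_2)\le\Lambda(m)$ once $t$ is small, depending on $P$.

Let $z_0$ be a zero of $P$. As $t\to0$, the dilation of $\Gamma_t$ by $1/t$ about $(z_0,0)$ converges smoothly on compact sets to the parabola $w^2=P'(z_0)z$. This parabola has nonzero curvature at its vertex.

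(a) Take $P$ to be the positive multiple of $z^J-2^{-J}$ with $|P'|=1$ at its $J$ zeros. The limiting parabolas are all congruent. So, for small $t$,
$$\|T_t\|(\mathbf B_1\cap\{|A|>c/t\})\ge cJt^2,$$
with $c>0$ independent of $J$. The quantity in (a) is thus at least $c^3J$, and $J$ is arbitrary.

(b) Choose the zeros of $P$ to be $(r/4)$-dense in $\{|z|\le1\}$. For small $t$, we have $|A|>2/r$ at the points of $\operatorname{spt}T_t$ over every zero. Each $X\in\operatorname{spt}T_t\cap\mathbf B_1$ is joined to such a point inside $\operatorname{spt}T_t\cap\mathbf B_{r/2}(X)$, by lifting the segment to the nearest zero. So $X$ is not $(r,0)$-regular. For the same reason, the regularity scale of [CN] is at most $r$ at every such $X$.

(c) Take the minimizer $\{zw=0\}\times\mathbb R^{m-2}$. Near a point of the axis $\{0\}\times\mathbb R^{m-2}$, its support is not contained in any Lipschitz $m$-dimensional graph. By compactness and scaling, there is $\eta>0$ such that no point of the axis is $(r,\eta)$-regular, for any $r$. Covering the axis in $\mathbf B_1$ requires at least $cr^{2-m}$ balls of radius $r$. ∎
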